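# A continuum of blow-up rates near the ground state for the mass-critical NLS

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the quintic NLS on $\mathbb R$ and the cubic NLS on $\mathbb R^2$ we construct one-bubble $H^1$ solutions with mass arbitrarily close to that of the ground state. They blow up in infinite time at any prescribed rate $t^\nu$, $\nu>0$, or in finite time at any prescribed rate $(T-t)^{-p}$, $p>2$. The bubble is steered by small wave packets, which exchange mass with it through a three-wave resonance.

## 1. Introduction

Let $d\in\{1,2\}$, $q=4/d$ and $f(u)=|u|^qu$. We study
$$\mathcal E(u):=i\partial_tu+\Delta u+f(u)=0,\qquad x\in\mathbb R^d. \tag{NLS}$$
Let $Q>0$ be the radial ground state, $\Delta Q-Q+Q^{q+1}=0$. "Radial" means even if $d=1$. Write
$$M(u)=\|u\|_2^2,\qquad D_\mu g=\mu^{-d/2}g(\cdot/\mu),\qquad \Sigma=\{g\in H^1: xg\in L^2\}.$$

### Previous results

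For mass slightly above $M(Q)$, two blow-up rates of $\|\nabla u(t)\|_2$ are known. One is the log-log rate (Perelman [P], Merle–Raphaël [MeR]). The other is the pseudo-conformal rate $(T-t)^{-1}$ (Bourgain–Wang [BW]; see also Martel–Naumkin [MN]). Raphaël [R] proved that in this mass range every finite time blow-up is either log-log or at least as fast as $(T-t)^{-1}$.

The existence of strictly faster blow-up, or of infinite time blow-up, in this mass range is stated as an open problem in [MaR, §1.2] and [MN, §1]. The existence of a continuum of rates is known for critical gKdV [MMR] and is listed as open for NLS in [MP].

To our knowledge, the fastest rates constructed so far, at any mass, are those of Martel–Raphaël [MaR]: $\log t$ in infinite time and $|\log(T-t)|/(T-t)$ in finite time. They require at least two bubbles. Chen [Ch] recently obtained the rate $\log t$ on $\mathbb T^2$, where a bubble interacts with its periodic images. The recent general theorems of Kwak–Kwon [KK] and Zhang [Z] concern lower bounds on the rate and the limiting mass distribution.

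### New results

**Theorem 1.** Let $\ell\in C^1([1,\infty))$ be positive, with
$$0<\nu_1\le -t\ell'(t)/\ell(t)\le\nu_2<\infty .$$
For every $\delta>0$ there are $T$ and a radial solution $u\in C([T,\infty);H^1)$ of (NLS), with $M(Q)<M(u)<M(Q)+\delta$, such that
$$\|u(t)-\zeta(t)D_{\lambda(t)}Q-e^{it\Delta}u_+\|_{H^1}\to0\qquad(t\to\infty)$$
for some $u_+\in H^1$, $|\zeta(t)|=1$ and $\lambda(t)\asymp\ell(t)$. In particular $\|\nabla u(t)\|_2\asymp1/\ell(t)$ for large $t$. If
$$\int_1^\infty (t\ell(t))^{2/3}\,\frac{dt}t<\infty,\tag{1}$$
then $u\in C([T,\infty);\Sigma)$.

**Theorem 2.** For every $p>2$ and $\delta>0$ there are $t_0>0$ and a radial solution $U\in C([-t_0,0);\Sigma)$ of (NLS) with $M(U)<M(Q)+\delta$ and
$$\|\nabla U(t)\|_2\asymp|t|^{-p}\qquad(t\uparrow0).$$
More generally, the rate $\big(|t|\,\ell(1/|t|)\big)^{-1}$ occurs for every $\ell$ as in Theorem 1 that satisfies (1).

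These theorems answer the questions above for $d=1,2$. They also show that there is no universal polynomial upper bound on the blow-up rate, even arbitrarily near the threshold mass. Here $\asymp$ denotes two-sided bounds up to constants. We make no claim about the powers $1<p\le2$ or about $d\ge3$.

### Method

The starting point is the idea of Ortoleva and Perelman [OP] for the energy-critical NLS, which follows [KST, DK]. One prescribes the scale of the bubble and treats the radiation as a free parameter that enforces it. Solutions of the linearized equation near the bubble are matched to almost free waves far away. One then solves from infinity, using only polynomial bounds for the linearized flow.

In [OP] the matching takes place at zero energy, through the slowly decaying tail of the ground state. Our $Q$ has no such tail, so we match inside the continuous spectrum. A suitable packet of amplitude $\varepsilon$ changes the mass of the bubble by $\varepsilon^3$ (§§3–4). The nonvanishing of this effect is analogous to a nonlinear Fermi golden rule [S], and we prove it analytically. Between collisions, the virial identity and the sharp Gagliardo–Nirenberg inequality control the bubble (§5). Brouwer's theorem synchronizes the packets with the bubble (§6).

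We also borrow Merle's compactness scheme [M], the use of radiation that avoids the bubble from [BW], and the use of phase factors in the Gagliardo–Nirenberg inequality from [Ba].

## 2. Preliminaries

Put $\langle g,h\rangle=\operatorname{Re}\int g\bar h$ and
$$L_+=-\Delta+1-(q+1)Q^q,\qquad L_-=-\Delta+1-Q^q .$$
With $A=(1+\frac q2)Q^q$ and $B=\frac q2Q^q$, define
$$\mathcal Lw=i\partial_sw+\Delta w-w+Aw+B\bar w,\qquad \mathcal N(w)=f(Q+w)-f(Q)-Aw-B\bar w .$$
Then $\mathcal E(e^{is}(Q+w))=e^{is}(\mathcal Lw+\mathcal N(w))$. Let $\mathcal N_2$ be the quadratic part of the polynomial $\mathcal N$. If $\mathcal Lw=0$, a direct computation gives
$$\frac d{ds}\operatorname{Im}\int\rho\,\bar w=-\langle\mathcal L\rho,w\rangle .\tag{2}$$

For $v\ne0$ set
$$G=\tfrac2{q+2}\int|v|^{q+2},\quad E=\|\nabla v\|_2^2-G,\quad V=\|xv\|_2^2,\quad P=\operatorname{Im}\int\bar v\,x\cdot\nabla v,$$
$$m=M(Q)-M(v),\qquad \mathcal C=EV-P^2,\qquad\lambda=(G(Q)/G(v))^{1/2}.$$
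Under $D_\mu$, the quantities $m,P,\mathcal C$ are invariant, while $E,V,\lambda$ are multiplied by $\mu^{-2},\mu^2,\mu$. Also $G(Q)=\|\nabla Q\|_2^2=\frac d2M(Q)$.

We use Strichartz estimates, the pseudo-conformal symmetry, and the Cauchy theory in $L^2$, $H^1$ and $\Sigma$ [C]. We also use the following classical facts.

* **(F1)** [W1, W3] $G(v)\le(M(v)/M(Q))^{2/d}\|\nabla v\|_2^2$. If $M(v_n)\le M(Q)$, $G(v_n)=G(Q)$ and $E(v_n)\to0$, then $v_n\to Q$ in $H^1$ up to phases and translations. For radial $v_n$ no translations are needed.
* **(F2)** [W2, Kw] $L_-\ge0$, with kernel spanned by $Q$. The operator $L_+$ has exactly one negative eigenvalue and no radial kernel. The function $Q$ and its derivatives decay exponentially.
* **(F3)** [W2] Radial solutions of $\mathcal Lw=0$ satisfy $\|w(s)\|_{H^1}\lesssim\langle s-s'\rangle^3\|w(s')\|_{H^1}$.
* **(F4)** [A] $\|\langle y\rangle^{-1}(-\Delta-k^2-i0)^{-1}\langle y\rangle^{-1}\|_{L^2\to L^2}\lesssim1/k$ for $k\ge1$.

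Suppose $v$ differs from a $\Sigma$ solution of (NLS) by a smooth rapidly decaying function, and $\mathcal E(v)=F$. The conservation laws and virial identities become
$$\begin{aligned}&M'=2\langle v,-iF\rangle,&&E'=2\langle-\Delta v-f(v),-iF\rangle,\\&V'=4P+2\langle xv,-ixF\rangle,\quad&&|P'-2E|\lesssim\|\langle x\rangle v\|_2\|F\|_{H^1}.\end{aligned}\tag{3}$$

**Lemma 1.** Let $0\neq v\in\Sigma$ be radial, with $m(v)\ge0$.

(a) $m\le\lambda^2\mathcal C/V\le\lambda^2E$. If also $m\le M(Q)/2$, then $\lambda^2\le C_dV$.

(b) If $\lambda^2E$ is small enough, then $\int vD_\lambda Q\ne0$, and the phase $\zeta(v)\in\mathbb S^1$ of this number satisfies
$$\|\overline{\zeta(v)}D_\lambda^{-1}v-Q\|_{H^1}^2\lesssim\lambda^2E.$$

*Proof.* (a) By (F1),
$$E\ge G\big((M(Q)/M)^{2/d}-1\big)\ge \frac{2Gm}{dM(Q)}=\frac m{\lambda^2}.$$
Apply this to $ve^{-iP|x|^2/(2V)}$, which has energy $\mathcal C/V$ and the same $m$ and $\lambda$. For the last claim, Hölder's inequality gives $M\le V/r^2+C(r/\lambda)^{4/(q+2)}$ for all $r>0$. Take $r$ to be a small multiple of $\lambda$.

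(b) Normalize $\lambda=1$. By (F1), $\zeta=\zeta(v)$ is defined and $g=g_1+ig_2=\bar\zeta v-Q$ is small in $H^1$. We have $\langle g_2,Q\rangle=0$, and $G(v)=G(Q)$ gives $\langle g_1,Q^{q+1}\rangle=O(\|g\|_{H^1}^2)$.

Since $L_+Q=-qQ^{q+1}$, the space $\{Q^{q+1}\}^\perp$ is the $L_+$-orthogonal complement of a negative direction. By (F2), $L_+$ is coercive on its radial part, and $L_-$ is coercive on $Q^\perp$. Therefore
$$E\ge E-m=\langle L_+g_1,g_1\rangle+\langle L_-g_2,g_2\rangle+O(\|g\|_{H^1}^3)\gtrsim\|g\|_{H^1}^2.\qquad\square$$

## 3. Wave packets

### 3.1. Linearized waves

Write $\omega=1+k^2$. Let $j_k(y)=\cos ky$ if $d=1$, and $j_k(y)=J_0(k|y|)$ if $d=2$. Put $\|g\|_{\rm w}=\|\langle y\rangle^{-1}g\|_2$. By (F4), for $\omega>\omega_0$ with $\omega_0$ large, a Neumann series solves
$$\psi_\omega=j_k+(-\Delta-k^2-i0)^{-1}(A\psi_\omega+B\chi_\omega),\qquad\chi_\omega=(-\Delta+2+k^2)^{-1}(A\chi_\omega+B\psi_\omega).$$
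The solution is radial and nonzero, and
$$\|\psi_\omega-j_k\|_{\rm w}+\|\chi_\omega\|_{\rm w}\lesssim k^{-1}\|j_k\|_{\rm w},\qquad \|j_k\|_{\rm w}\lesssim k^{-(d-1)/2}.\tag{4}$$

The resolvents multiplied on both sides by $Q^{q/2}$ are smooth in $k$ as operators on $L^2$, because the $k$-derivatives of their kernels grow polynomially. Together with elliptic regularity, this shows that $\chi_\omega$ and $g_\omega:=A\psi_\omega+B\chi_\omega$ are smooth in $\omega$ with values in the Schwartz class. Hence $\psi_\omega$ and $\nabla\psi_\omega$ are bounded, and all derivatives of $\psi$ in $(\omega,y)$ grow at most polynomially in $y$, locally uniformly in $\omega$.

The functions $X_\omega=\psi_\omega+\chi_\omega$ and $Y_\omega=\psi_\omega-\chi_\omega$ solve
$$L_+X=\omega Y,\qquad L_-Y=\omega X.\tag{5}$$
For complex-valued $\alpha\in C_c^\infty(\omega_0,\infty)$ define
$$w_\alpha(s)=\int\Big(\alpha(\omega)e^{-i\omega s}\psi_\omega+\overline{\alpha(\omega)e^{-i\omega s}\chi_\omega}\Big)d\omega .$$
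Then $\mathcal Lw_\alpha=0$. Integration by parts in $\omega$ shows that $Qw_\alpha$ is a Schwartz function of $(s,y)$.

**Lemma 2.** There are radial $\varphi_\pm$, complex-linear in $\alpha$, with $\hat\varphi_\pm\in C_c^\infty(\mathbb R^d\setminus\{0\})$ and $\|\varphi_+\|_2=\|\varphi_-\|_2$, such that
$$\|e^{is}w_\alpha(s)-e^{is\Delta}\varphi_\pm\|_\Sigma=O(|s|^{-\infty})\qquad(s\to\pm\infty).$$
Moreover $w_\alpha\in L^\infty_sH^1\cap L^4_sL^\infty$ and $\|w_\alpha(s)\|_\Sigma\lesssim\langle s\rangle$.

*Proof.* The $\chi$-part of $w_\alpha$ is Schwartz in $(s,y)$, and so is $g(s)=\int\alpha e^{-ik^2s}g_\omega\,d\omega$. Let $\varphi_-=\int\alpha j_k\,d\omega$. The equation for $\psi_\omega$ gives
$$\int\alpha e^{-ik^2s}\psi_\omega\, d\omega=e^{is\Delta}\varphi_-+i\int_{-\infty}^se^{i(s-s')\Delta}g(s')\,ds'.$$
This proves the bounds and the asymptotics, with
$$\hat\varphi_+(\xi)=\hat\varphi_-(\xi)+2\pi i\,\alpha(1+|\xi|^2)\,\hat g_{1+|\xi|^2}(\xi).$$
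By (2), $\operatorname{Im}\int w_\alpha\overline{w_{i\alpha}}$ is constant. Its limits at $\pm\infty$ are $-\|\varphi_\pm\|_2^2$. $\square$

### 3.2. The three-wave interaction does not vanish

**Proposition 3.** There is $\alpha$ such that
$$\Gamma(\alpha):=-2\int_{\mathbb R}\langle\mathcal N_2(w_\alpha),w_{i\alpha}\rangle\,ds=1 .$$

*Proof.* The cubic Taylor term of $|Q+w|^{q+2}/(q+2)$ is
$$H(w)=Q^{q-1}\big(\gamma_1(\operatorname{Re}w)^3+\gamma_2\operatorname{Re}w\,(\operatorname{Im}w)^2\big),$$
where $(\gamma_1,\gamma_2)=(10/3,2)$ for $d=1$ and $(1,1)$ for $d=2$. Let $I(\alpha)=\iint H(w_\alpha)\,dy\,ds$. Then
$$\Gamma(\alpha)=-2\,\partial_\vartheta I(e^{i\vartheta}\alpha)|_{\vartheta=0},\qquad I(-\alpha)=-I(\alpha).$$
If $I(\alpha)\ne0$, then $\Gamma(e^{i\vartheta}\alpha)\neq0$ for some $\vartheta$, and a real multiple of $e^{i\vartheta}\alpha$ has $\Gamma=1$. So suppose, for a contradiction, that $I\equiv0$.

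*Step 1: reduction to a linear condition.* We have
$$\operatorname{Re}w_\alpha=\operatorname{Re}\int\alpha e^{-i\omega s}X_\omega\,d\omega,\qquad\operatorname{Im}w_\alpha=\operatorname{Im}\int\alpha e^{-i\omega s}Y_\omega\,d\omega.$$
The coefficient of $z_1z_2\bar z_3$ in $I(z_1\alpha_1+z_2\alpha_2+z_3\alpha_3)$ is therefore
$$\frac\pi2\iint\alpha_1(\omega_1)\alpha_2(\omega_2)\overline{\alpha_3(\omega_3)}\,\mathcal A(\omega_1,\omega_2)\,d\omega_1d\omega_2,\qquad\omega_3=\omega_1+\omega_2 .$$
Here, with $X_i=X_{\omega_i}$ and $Y_i=Y_{\omega_i}$,
$$\mathcal A=\int Q^{q-1}\Big(3\gamma_1X_1X_2\bar X_3+\gamma_2\big(X_1Y_2\bar Y_3+Y_1X_2\bar Y_3-Y_1Y_2\bar X_3\big)\Big)dy.$$
Since $\mathcal A$ is continuous, it vanishes identically.

Fix $\omega_1$ and let $\omega_2\to\infty$, so that $k_3-k_2\to0$. By (4),
$$\mathcal A=(3\gamma_1+\gamma_2)\int Q^{q-1}X_1\,j_{k_2}j_{k_3}\,dy+O(k_2^{-d}).$$
The functions $(k_2|y|)^{d-1}j_{k_2}j_{k_3}$ are uniformly bounded. By the Riemann–Lebesgue lemma they converge weak-$*$ to a positive constant. For $d=2$ this uses $J_0(r)=\sqrt{2/(\pi r)}\cos(r-\pi/4)+O(r^{-3/2})$. Hence
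$$\int Q^{q-1}X_\omega\,|y|^{1-d}\,dy=0\qquad\text{for all }\omega>\omega_0.\tag{6}$$

*Step 2: (6) is false for $d=2$.* The function $\Phi(r)=\int_0^rJ_0$ is bounded and tends to $1$. Thus
$$k\int_0^\infty Q(r)J_0(kr)\,dr=-\int_0^\infty Q'(r)\Phi(kr)\,dr\to Q(0).$$
Let $\eta=X_\omega-j_k$. By (4), $\|\eta\|_{\rm w}\lesssim k^{-3/2}$. The equations for $\psi_\omega,\chi_\omega$ and interior elliptic estimates give $\|\eta\|_{H^2(|y|<1)}\lesssim k^{1/2}$. By interpolation, $\|\eta\|_{L^3(|y|<1)}\lesssim k^{-7/6}$. Since $|y|^{-1}\in L^{3/2}(|y|<1)$, the integral in (6) equals $2\pi Q(0)/k+o(1/k)$. This is nonzero for large $k$.

*Step 3: (6) is false for $d=1$.* Let $h=\operatorname{sech}2y$, so that $Q^4=3h^2$. We have
$$(h^r)''=4r^2h^r-4r(r+1)h^{r+2},\qquad\int h^{r+2}=\frac r{r+1}\int h^r.$$
Let $\mathsf x_r$ and $\mathsf y_r$ be the averages of $X_\omega$ and $Y_\omega$ for the probability density $h^r/\int h^r$. Testing (5) against $h^r$ gives
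$$\begin{aligned}\tfrac r{r+1}\big(4r(r+1)-15\big)\,\mathsf x_{r+2}&=(4r^2-1)\mathsf x_r+\omega\,\mathsf y_r,\\ \tfrac r{r+1}\big(4r(r+1)-3\big)\,\mathsf y_{r+2}&=(4r^2-1)\mathsf y_r+\omega\,\mathsf x_r.\end{aligned}$$
Condition (6) says $\mathsf x_{3/2}=0$. At $r=3/2$ the first left-hand side vanishes, so $\mathsf y_{3/2}=0$. The second equation then gives $\mathsf y_{7/2}=0$.

For $r=\frac72,\frac{11}2,\dots$, the matrix taking $(\mathsf x_r,\mathsf y_r)$ to $(\mathsf x_{r+2},\mathsf y_{r+2})$ is affine in $\omega$ and equals $\mathrm{Id}+O((1+|\omega|)r^{-2})$. At $\omega=0$ it is diagonal with positive entries. The ordered product therefore converges to an entire matrix function $\Pi(\omega)$ with $\Pi_{11}(0)>0$ and $\Pi_{21}(0)=0$. The densities concentrate at $0$ as $r\to\infty$, so
$$(X_\omega(0),Y_\omega(0))=\mathsf x_{7/2}\,(\Pi_{11}(\omega),\Pi_{21}(\omega)).$$
Here $\mathsf x_{7/2}\ne0$, because $(X_\omega,Y_\omega)$ is a nonzero even solution of (5).

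As in [OP, Lemma 4.1], let $(X^J,Y^J)$ be the solution of (5) that behaves like $e^{-\kappa y}(1,-1)$ at $+\infty$, where $\kappa=\sqrt{1+\omega}$. It is analytic in $\omega$ in a complex neighbourhood of $[0,\infty)$. Indeed, the free kernels in the Volterra equation for $e^{\kappa y}(X^J,Y^J)$ are
$$e^{-\kappa r}\frac{\sinh\kappa r}\kappa,\qquad e^{-\kappa r}\frac{\sinh(\sqrt{1-\omega}\,r)}{\sqrt{1-\omega}}\qquad(r\ge0).$$
They are analytic and $O(e^r)$ in such a neighbourhood, while the potential is $O(e^{-4y})$.

The Wronskian $X(X^J)'-X'X^J+Y(Y^J)'-Y'Y^J$ is constant in $y$ for solutions $(X,Y)$ of (5). For the bounded solution $(X_\omega,Y_\omega)$ it tends to $0$ at $+\infty$. Evaluating it at $y=0$ gives
$$\Pi_{11}(\omega)(X^J)'(0)+\Pi_{21}(\omega)(Y^J)'(0)=0$$
for $\omega>\omega_0$, and by analyticity also for $\omega=0$. So $(X^J)'(0)=0$ at $\omega=0$. But at $\omega=0$, $X^J$ is a nonzero solution of $L_+X=0$ that decays at $+\infty$, hence a nonzero multiple of $Q'$. This contradicts $Q''(0)\neq0$. $\square$

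Fix this $\alpha$ and its $\varphi_\pm$. Write $w=w_\alpha$ and $w^\sharp=w_{i\alpha}$. By Lemma 2, $w^\sharp=iw+O(|s|^{-\infty})$ in $\Sigma$ as $|s|\to\infty$.

### 3.3. Packets away from the bubble

Fix an integer $n_0\ge300+9\nu_2$.

**Lemma 4.** There are $0<c_1<c_2$ and smooth radial functions $z^a(s,y)$, defined for $|s|\ge1$ and $a\in\mathbb C$ with $|a|\le1$, with the following properties. They are polynomial in $a,\bar a$, satisfy $z^{\zeta a}=\zeta z^a$ for $|\zeta|=1$, and are supported in $c_1|s|\le|y|\le c_2|s|$. Moreover
$$|z^a|+|\nabla z^a|\lesssim|a||s|^{-d/2},\qquad\|\mathcal E(z^a)\|_\Sigma\lesssim|a||s|^{1-n_0},\tag{7}$$
$$\|z^a(s)-ae^{is\Delta}\varphi_\pm\|_\Sigma\lesssim|s|\big(|a|^3+|a||s|^{-n_0}\big)\qquad(\pm s\ge1).\tag{8}$$
The difference in (8) tends to $0$ in $H^1$ as $s\to\pm\infty$.

*Proof.* Let $\mathcal TU(s,y)=|s|^{-d/2}e^{i|y|^2/(4s)}U(-1/s,y/|s|)$. Then $\mathcal E(\mathcal TU)=s^{-2}\mathcal T\mathcal E(U)$, and for $|s|\geq 1$
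$$\|\mathcal TU(s)\|_{H^1}+|s|^{-1}\|y\,\mathcal TU(s)\|_2\lesssim\|U(-1/s)\|_\Sigma.$$
For $\pm s>0$ we have $e^{is\Delta}\varphi_\pm=\mathcal T(e^{i\tau\Delta}U_\pm)$, where $U_\pm$ is a constant multiple of $\hat\varphi_\pm(\cdot/2)$.

Let $U^a_\pm(\tau)$ be the Taylor polynomial of degree $n_0$ of the formal power series solution of (NLS) with data $aU_\pm$ at $\tau=0$. Since $f$ is a polynomial, the coefficients are smooth and supported in $\operatorname{supp}U_\pm$. They differ from the Taylor coefficients of $ae^{i\tau\Delta}U_\pm$ by $O(|a|^3)$, and $\mathcal E(U_\pm^a)=O(|a||\tau|^{n_0})$, in every $C^k$ norm. Set $z^a=\mathcal TU^a_\pm$ for $\pm s\ge1$. $\square$

## 4. One collision

Put $\theta=1/100$.

**Proposition 5.** Fix $L\ge1$. Let $b>0$ be small in terms of $L$, let $\varepsilon=b^{2/3}$, and let $L^{-1}\le Sb^\theta\le L$. Let $Z$ be smooth and radial on $[-S,S]\times\mathbb R^d$, with compact support in $\{|y|\ge S\}$, and suppose that
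$$\|Z(s)\|_{W^{1,\infty}}^q\le Lb,\qquad\|\mathcal E(Z)(s)\|_\Sigma\le Lb^2.$$
Let $v_-\in\Sigma$ be radial, with
$$\|v_--e^{-iS}Q\|_{H^1}\le Lb,\quad V(v_-)\le L,\quad|P(v_-)|\le Lb,\quad|E(v_-)|\le Lb^2.$$
Then the solution of (NLS) with $u(-S)=v_-+z^\varepsilon(-S)+Z(-S)$ exists on $[-S,S]$ and satisfies $\|u-Z-e^{is}Q\|_{H^1}\lesssim\varepsilon$ there. Moreover $v_+=u(S)-z^\varepsilon(S)-Z(S)$ satisfies
$$\begin{aligned}m(v_+)&=m(v_-)+b^2+O(b^{2+1/6}),&E(v_+)&=E(v_-)+b^2+O(b^{2+1/6}),\\P(v_+)&=P(v_-)+O(b^{1+1/6}),&V(v_+)&=V(v_-)+O(b^{1/6}).\end{aligned}\tag{9}$$
The implicit constants may depend on $L$.

*Proof.* Write
$$U=u-Z=e^{is}(Q+W),\qquad W=\varepsilon w+\rho,\qquad\tilde v=e^{is}(Q+\rho).$$
By Lemma 2 and (8),
$$\|\tilde v(\pm S)-v_\pm\|_\Sigma=\|z^\varepsilon(\pm S)-\varepsilon e^{\pm iS}w(\pm S)\|_\Sigma\lesssim Sb^2.\tag{10}$$
We have $\mathcal L\rho=e^{-is}F-\mathcal N(W)$, where
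$$F=\mathcal E(U)=-\big(f(U+Z)-f(U)-f(Z)\big)-\mathcal E(Z)$$
is supported in $|y|\ge S$.

*Step 1: size of $\rho$.* On subintervals $[-S,s]$ use the norm $\|g\|_{\mathcal X}=\|g\|_{L^\infty H^1}+\|g\|_{L^4L^\infty}$. By (F3) and then Strichartz estimates,
$$\|\rho\|_{\mathcal X}\lesssim S^4\big(\|\rho(-S)\|_{H^1}+\|\mathcal L\rho\|_{L^1H^1}\big).$$
For $n\le5$, Hölder's inequality gives $\|g_1\cdots g_n\|_{L^1H^1}\lesssim S\prod\|g_i\|_{\mathcal X}$.

Assume $\|\rho\|_{\mathcal X}\le\varepsilon$. Each monomial of $f(U+Z)-f(U)-f(Z)$ contains both $U$ and $Z$. On the support of $Z$, $Q$ is exponentially small in $S$. Since also $\varepsilon^q\le b$, we obtain
$$\|F\|_{L^1H^1}\lesssim S\varepsilon b,\qquad\|\mathcal N(W)\|_{L^1H^1}+\|\mathcal N(\rho)\|_{L^1H^1}\lesssim S\varepsilon^2.$$
Hence $\|\rho\|_{\mathcal X}\lesssim S^4(b+S\varepsilon^2)\lesssim S^4b=o(\varepsilon)$. By continuity, the solution exists and these bounds hold on all of $[-S,S]$. They also give
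$$\|\mathcal N(W)-\varepsilon^2\mathcal N_2(w)\|_{L^1L^2}\lesssim S^5\varepsilon b.$$

*Step 2: mass.* Let $[\,\cdot\,]$ denote the increment from $-S$ to $S$. By (3) and the support of $F$, $[M(U)]=O(S\varepsilon^2b)$. Also
$$M(U)=M(\tilde v)+\varepsilon^2M(w)+2\varepsilon\langle Q+\rho,w\rangle .$$
Both $[M(w)]$ and $[\langle Q,w\rangle]$ are $O(S^{-\infty})$. Thus
$$[m(\tilde v)]=2\varepsilon[\langle\rho,w\rangle]+O(S\varepsilon^2b).$$
At $s=\pm S$ we have $\langle\rho,w\rangle=-\operatorname{Im}\int\rho\,\overline{w^\sharp}+O(S^{-\infty})$. By (2) and Proposition 3,
$$[\langle\rho,w\rangle]=-\varepsilon^2\int_{\mathbb R}\langle\mathcal N_2(w),w^\sharp\rangle\,ds+O(S^5\varepsilon b)=\tfrac12\varepsilon^2+O(S^5\varepsilon b).$$
Therefore $[m(\tilde v)]=b^2+O(S^5\varepsilon^2b)$. Note that $S^5\varepsilon^2b\asymp b^{7/3-1/20}\le b^{2+1/6}$.

*Step 3: the other functionals.* The forcing
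$$\tilde F=\mathcal E(\tilde v)=F+e^{is}(\mathcal N(\rho)-\mathcal N(W))$$
satisfies $\|\tilde F\|_{L^1H^1}\lesssim S\varepsilon^2$. By (3), $E(\tilde v)=O(S\varepsilon^2)$ throughout. Since $Q$ is a critical point of $E+M$, (3) also gives
$$|[(E+M)(\tilde v)]|\lesssim\|\rho\|_{L^\infty H^1}\|\tilde F\|_{L^1H^1}\lesssim S^5\varepsilon^2b.$$

Let $\Theta=\sup_s\|\langle y\rangle\tilde v\|_2$, which is finite and bounded below. Putting the weight on one factor $W$ or $\rho$ gives $\|y\tilde F\|_{L^1L^2}\lesssim S\varepsilon\Theta$. By (3), $P(\tilde v)$ varies by $O(S^2\varepsilon^2\Theta)$, and $V(\tilde v)$ varies by $O(Sb+S^3\varepsilon^2\Theta+S\varepsilon\Theta^2)$. Hence $\Theta\lesssim1$, and (9) holds with $\tilde v(\pm S)$ in place of $v_\pm$.

Finally, the differences in (10) pair with $e^{\pm iS}Q$ to $O(S^{-\infty})$. So replacing $\tilde v(\pm S)$ by $v_\pm$ changes $M$ and $E+M$ by $O(Sb^2\varepsilon)$, and changes $P$ and $V$ by $O(Sb^2)$. This proves (9). $\square$

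## 5. A sequence of collisions

We reverse time, so that the bubble expands as $t$ increases from $-\infty$.

### 5.1. Parameters

Choose $c_0\in(0,1)$, depending only on $d$, such that
$$1\le V\le9\quad\text{and}\quad \frac V{2V(Q)}\le\lambda^2\le C_dV\qquad\Longrightarrow\qquad c_0\le\lambda\le c_0^{-1}.\tag{11}$$
Next fix $K\ge20$ such that
$$K^{\nu_1}>\frac{2c_2}{c_0^2c_1}+\frac{20\sqrt{V(Q)}}{c_0}.\tag{12}$$
Put $\sigma=\min\{1/6,\,1/(1+2\nu_2)\}$ and
$$\tau_j=K^j,\qquad\ell_j=\ell(\tau_j),\qquad b_j=\ell_j^2/\tau_j,\qquad e_j=(\ell_{j-1}/\tau_j)^2,$$
$$\varepsilon_j=(\ell_j\sqrt{e_j}/c_0)^{2/3},\qquad h_j=\ell_j^2b_j^{-\theta},\qquad t_j=-\tau_j,\qquad t_j^\pm=t_j\pm h_j.$$

We use the indices $J\le j\le N$, where $J$ is large. In particular $\ell_{J-1}\le1$. From now on implicit constants may depend on $d,\ell,K$, but not on $j,J,N$ or the packet parameters below. We have $K^{\nu_1}\le\ell_{j-1}/\ell_j\le K^{\nu_2}$, $h_j=o(\tau_j)$, and
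$$\ell_j^2e_j\asymp b_j^2,\quad e_{j+1}\le K^{-2}e_j,\quad b_j\gtrsim\tau_j^{-1-2\nu_2},\quad\varepsilon_j\asymp b_j^{2/3},\quad\varepsilon_j/\ell_j\asymp\ell_j^{1/3}\tau_j^{-2/3}.$$

Packet $n$ has parameters in the compact convex set
$$\mathcal P_n=\{(\mu_n,a_n)\in\mathbb R\times\mathbb C:\ c_0\ell_n\le\mu_n\le\ell_n/c_0,\ |a_n|\le\varepsilon_n\}.$$
For $|t-t_n|\ge h_n$ it is defined by
$$z_n(t)=D_{\mu_n}z^{a_n}\big((t-t_n)/\mu_n^2\big).$$
Note that $\|z_n(t)\|_{H^1}\lesssim\varepsilon_n/\ell_n$.

*Stage $j$* consists of the *window* $[t_j^-,t_j^+]$ followed by the *flight* $[t_j^+,t_{j-1}^-]$. Packet $j$ is called *active* throughout this stage. Packet $j-1$, if present, is active during the flight. All other packets are *passive*.

### 5.2. The radiation field

In the next lemma we rescale to $y=x/\ell_j$ and $s=(t-t_j)/\ell_j^2$. The stage then has length $O(1/b_j)$. Put
$$R=\tau_j/\ell_j,\qquad \|g\|_*=\|g\|_{H^1}+b_j\|yg\|_2 ,$$
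and note that $b_j^{-1/2}\le R\le b_j^{-1}$.

**Lemma 6.** The following hold during stage $j$, for any packet parameters.

(a) The passive packets have disjoint supports. Their sum $Z_0$ is supported in $|y|\gtrsim R$, and
$$\|Z_0\|^q_{W^{1,\infty}}\lesssim R^{-2}\le b_j,\qquad\|\mathcal E(Z_0)\|_\Sigma\lesssim b_j^3.$$

(b) During the flight, the sum $Z$ of all packets is supported in $|y|\gtrsim b_j^{-\theta}$, and
$$\int\|Z\|_{W^{1,\infty}}^q\,ds\lesssim b_j^\sigma,\qquad\int\|\mathcal E(Z)\|_*\,ds\lesssim b_j^{1+\sigma}.$$

*Proof.* (a) For a passive packet, $|t-t_n|$ lies between $\frac12\max(|t|,\tau_n)$ and $\max(|t|,\tau_n)$. With $r_n=\max(|t|,\tau_n)/\ell_n$, its support lies in
$$\tfrac12c_0c_1r_n\le|x|\le c_2r_n/c_0.$$
Since $r_{n+1}\ge K^{\nu_1}r_n$, these annuli are disjoint by (12). Also $r_n/\ell_j\gtrsim R$.

By (7) and $\varepsilon_n/\ell_n\lesssim1$, every packet satisfies, in the rescaled variables,
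$$|z_n|+|\nabla z_n|\lesssim\varepsilon_n(1+\ell_j/\ell_n)|y|^{-d/2}\lesssim|y|^{-d/2}.\tag{13}$$
This gives the $W^{1,\infty}$ bound.

Let $n'=\max(j,n)$. A passive packet has $|t-t_n|/\mu_n^2\gtrsim\tau_{n'}$. Passing from its own variables to $(s,y)$ costs at most $C\ell_{n'}^{-3}\lesssim\tau_{n'}^{3\nu_2}$ in the residual bound (7). Thus
$$\|\mathcal E(z_n)\|_\Sigma\lesssim\varepsilon_n\tau_{n'}^{1+3\nu_2-n_0}\lesssim\varepsilon_nb_j^3,$$
and we sum over $n$.

(b) For an active packet put $s'=|t-t_n|/\ell_j^2$, so that $b_j^{-\theta}\lesssim s'\lesssim b_j^{-1}$. The packet is supported in $|y|\asymp s'$ and has $W^{1,\infty}$ norm $O(\varepsilon_js'^{-d/2})$. Hence
$$\int\|Z\|_{W^{1,\infty}}^q\,ds\lesssim\varepsilon_j^q+R^{-2}b_j^{-1}=\varepsilon_j^q+\tau_j^{-1}\lesssim b_j^\sigma.$$
By (a) and (7), the individual residuals contribute $O(b_j^2)$ to $\int\|\mathcal E(Z)\|_*\,ds$.

It remains to bound $f(Z)-\sum f(z_n)$. This vanishes except where an active packet overlaps another packet, and at most three packets overlap at any point. Overlaps occur only in $|y|\gtrsim R$. For a passive partner this follows from (a). Two active packets can overlap only if $|t-t_j|\asymp|t-t_{j-1}|\asymp\tau_j$, and then $|y|\asymp1/b_j$.

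Every mixed monomial contains an active factor. By (13), it and its gradient are $O(\varepsilon_j|y|^{-d/2-2})$. The total contribution is therefore
$$\lesssim\int_{s'\gtrsim R}\varepsilon_js'^{-2}\,ds'\lesssim\varepsilon_j/R\lesssim b_j^{7/6}.\qquad\square$$

### 5.3. The inductive step

Let $\Lambda_j=V(Q)+\sum_{n>j}b_n^{\sigma/2}$. For $J$ large, $\Lambda_{J-1}\le2V(Q)$. Say that a nonzero radial $v\in\Sigma$ satisfies $(H_j)$ if
$$m\ge0,\qquad E\le2e_{j+1},\qquad c_0\ell_j\le\lambda\le\ell_j/c_0,\qquad V\le\Lambda_j\lambda^2,\qquad\mathcal C\le\Lambda_jm .$$
For such $v$, Lemma 1(b) applies. Define the *tuned parameters* $\mathbf p_j(v)=(\mu,a)\in\mathcal P_j$ by
$$\mu=\lambda(v),\qquad a=\zeta(v)\,e^{ih_j/\mu^2}(\mu\sqrt{e_j})^{2/3}.$$
They depend continuously on $v$ in $H^1$.

**Proposition 7.** Let $J$ be large and let $v_j$ satisfy $(H_j)$. Give packet $j$ the parameters $\mathbf p_j(v_j)$, and give each other packet $n$ arbitrary parameters in $\mathcal P_n$. Let $Z=\sum_{n=J}^Nz_n$.

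Then the solution with $u(t_j^-)=v_j+Z(t_j^-)$ exists throughout stage $j$, and $v_{j-1}:=(u-Z)(t_{j-1}^-)$ satisfies $(H_{j-1})$. Moreover, for every $t$ in the stage there are $|\zeta|=1$ and $\lambda\asymp\ell_j$ with
$$\Big\|u(t)-\zeta D_\lambda Q-\sum_{J\le n<j}z_n(t)\Big\|_{H^1}\lesssim\varepsilon_j/\ell_j.\tag{14}$$

*Proof. The window.* Put $\mu=\lambda(v_j)$, $b=\mu\sqrt{e_j}\asymp b_j$ and $S=h_j/\mu^2$. Rescale by $\mu$ around $t_j$ and multiply by $\overline{\zeta(v_j)}e^{-iS}$. Packet $j$ becomes $z^\varepsilon$ with $\varepsilon=b^{2/3}$. The hypotheses of Proposition 5, with background $Z_0$, follow from $(H_j)$, Lemma 1 (which includes $P^2\le EV$) and Lemma 6(a).

Use subscripts $\pm$ for the functionals of $u-Z$ at $t_j^\pm$. In the original variables, (9) gives
$$m_+=m_-+b^2+O(b^{2+\sigma}),\qquad E_+=E_-+e_j(1+O(b^\sigma)),\qquad V_+\le4V(Q)\mu^2,$$
and
$$\mathcal C_+=\mathcal C_-+b^2V_-/\mu^2+O(b^{2+\sigma})\le\Lambda_jm_++O(b^{2+\sigma}).\tag{15}$$
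Since $0\le m_-\le\mu^2E_-$ and $E_-\le 2K^{-2}e_j$, we get $m_+\asymp b^2$ and $\frac12e_j\le E_+\le\frac32e_j$.

*The flight.* Use the units of Lemma 6, with $s=0$ at $t_j^+$. In these units $E_+\asymp b^2$, $V_+\lesssim1$, $|P_+|\lesssim b$ and $0\le s\lesssim1/b$. Let $v=u-Z$ and
$$V_0(s)=V_++4P_+s+4E_+s^2\lesssim1.$$
Make the bootstrap assumptions
$$\tfrac12m_+\le m(v)\le2m_+,\qquad E(v)\le2E_+,\qquad V(v)\le V_0+1.$$
Lemma 1(a) gives $m/E\le\lambda^2\lesssim V$, so $\lambda\asymp1$. Lemma 1(b) then gives
$$\|v-\zeta(v)D_\lambda Q\|_{H^1}\lesssim b.\tag{16}$$
Let $\Omega=\{|y|\ge cb^{-\theta}\}$ contain the support of $Z$. By (16), the decay of $Q$ and the radial Sobolev inequality,
$$\|v\|_{H^1(\Omega)}+\|v\|_{L^\infty(\Omega)}+b\|yv\|_2\lesssim b.$$
The forcing $F=\mathcal E(v)=-(f(v+Z)-f(v)-f(Z))-\mathcal E(Z)$ is supported in $\Omega$, and
$$\|F\|_*\lesssim b\big(\|Z\|_{W^{1,\infty}}^q+b^q\big)+\|\mathcal E(Z)\|_* .$$
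By Lemma 6(b), $\int\|F\|_*\,ds\lesssim b^{1+\sigma}$. By (3),
$$|m'|+|E'|\lesssim b\|F\|_*,\qquad|P'-2E|\lesssim\|F\|_*,\qquad|V'-4P|\lesssim b^{-1}\|F\|_*.$$
Integrating these in order,
$$\begin{aligned}m&=m_++O(b^{2+\sigma}),&E&=E_++O(b^{2+\sigma}),\\P&=P_++2E_+s+O(b^{1+\sigma}),\quad&V&=V_0+O(b^\sigma).\end{aligned}\tag{17}$$
This closes the bootstrap for $J$ large, and the solution exists on the whole flight. Estimate (14) follows from Proposition 5 in the window and from (16) in the flight, since $\sum_{n\ge j}\varepsilon_n/\ell_n\lesssim\varepsilon_j/\ell_j$.

*Verification of $(H_{j-1})$.* Return to the original variables, at time $t_{j-1}^-$. By (17), $m\asymp b^2>0$, $E\le2e_j$ and $\mathcal C=\mathcal C_++O(b^{2+\sigma})$. Lemma 1(a) and (15) give, for $J$ large,
$$V/\lambda^2\le\mathcal C/m\le\Lambda_j+O(b^\sigma)\le\Lambda_{j-1}.$$
The flight lasts $\Delta t\in[0.9\,\tau_j,\tau_j]$, so $2\sqrt{E_+}\,\Delta t\in[1.2\,\ell_{j-1},\,2.5\,\ell_{j-1}]$. By $P_+^2\le E_+V_+$ and (12),
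$$\big|\sqrt{V_0}-2\sqrt{E_+}\,\Delta t\big|\le\sqrt{V_+}\le\ell_{j-1}/10.$$
Thus $\ell_{j-1}^2\le V\le9\ell_{j-1}^2$. Lemma 1(a) and (11), rescaled by $\ell_{j-1}$, give $c_0\ell_{j-1}\le\lambda\le\ell_{j-1}/c_0$. $\square$

## 6. Proofs of the theorems

### Proof of Theorem 1

*Synchronization.* Fix $N\ge J$ and let $\mathcal P=\prod_{n=J}^N\mathcal P_n$. We define a map $\mathbf p\mapsto\mathbf p'$ from $\mathcal P$ to itself.

Start with $v_N=D_{\ell_N}Q$, which satisfies $(H_N)$. For $j=N,N-1,\dots,J$, set $\mathbf p_j'=\mathbf p_j(v_j)$. Then apply Proposition 7, taking the parameters of packets $n\ge j$ from $\mathbf p'$ and those of packets $n<j$ from $\mathbf p$. This produces $v_{j-1}$ satisfying $(H_{j-1})$, and the recursion continues.

The map is continuous, by continuous dependence for (NLS) in $H^1$. By Brouwer's theorem it has a fixed point. At a fixed point all stages use the same packets, so the solutions on consecutive stages agree at their common endpoint. We obtain a solution $u_N$ on $[t_N^-,t_*]$, where $t_*=t_{J-1}^-$, that satisfies (14) on every stage.

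*Compactness.* Pass to a subsequence along which the parameters of each packet converge. The function $u_N(t_*)$ is the sum of $\sum_{n=J}^N z_n(t_*)$ and a function satisfying $(H_{J-1})$, which is bounded in $\Sigma$. Since $\sum\varepsilon_n/\ell_n<\infty$, a further subsequence converges in $L^2$ to some $u_*\in H^1$.

Let $u$ be the maximal $H^1$ solution with $u(t_*)=u_*$. By continuous dependence in $L^2$, $u_N(t)\to u(t)$ in $L^2$ for each $t\le t_*$ in its lifespan. Estimate (14) passes to the limit by weak lower semicontinuity. It bounds the $H^1$ norm on bounded time intervals, so $u$ exists on $(-\infty,t_*]$.

*Asymptotics and mass.* With the limiting parameters, put
$$u_-=\sum_{n\ge J}a_ne^{-it_n\Delta}D_{\mu_n}\varphi_-\in H^1.$$
By Lemma 4, for each $n$,
$$\|z_n(t)-a_ne^{i(t-t_n)\Delta}D_{\mu_n}\varphi_-\|_{H^1}\to0\qquad(t\to-\infty).$$
These norms are dominated by the summable sequence $C\varepsilon_n/\ell_n$. So (14) gives
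$$\|u(t)-\zeta(t)D_{\lambda(t)}Q-e^{it\Delta}u_-\|_{H^1}\to0,\qquad\lambda(t)\asymp\ell(|t|).$$
Since $D_\lambda Q\to0$ in $H^{-1}$ as $\lambda\to0$, it follows that $M(u)=M(Q)+M(u_-)$. The summands of $u_-$ are nonzero, and their Fourier supports are disjoint by (12). Hence
$$0<M(u_-)\lesssim\sum_{n\ge J}\varepsilon_n^2,$$
and $M(u_-)<\delta$ for $J$ large.

*Finite variance.* At time $t_*$ the packets $n>J$ have disjoint supports, and
$$\|xz_n(t_*)\|_2^2\lesssim(\varepsilon_n\tau_n/\ell_n)^2\asymp(\tau_n\ell_n)^{2/3}.$$
Under (1) this is summable. Then $u_N(t_*)$ is bounded in $\Sigma$, so $u_*\in\Sigma$, and the flow preserves $\Sigma$.

The solution $\overline{u(-t)}$ has all the stated properties. $\square$

### Proof of Theorem 2

Let $\ell$ satisfy (1), and let $u$ be the $\Sigma$ solution of Theorem 1. For small $t<0$ define
$$U(t,x)=|t|^{-d/2}e^{i|x|^2/(4t)}\,u(1/|t|,\,x/|t|).$$
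This is a $\Sigma$ solution of (NLS) with the same mass. Conservation of $E(u)$ gives $G(u(\tau))\asymp\ell(\tau)^{-2}$ for large $\tau$. Conservation of $E(U)$ then gives
$$\|\nabla U(t)\|_2^2=E(U)+|t|^{-2}G(u(1/|t|))\asymp\big(|t|\,\ell(1/|t|)\big)^{-2}\qquad(t\uparrow0).$$
For $p>2$, the function $\ell(\tau)=\tau^{1-p}$ satisfies (1) and yields the rate $|t|^{-p}$. $\square$
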